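\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\def\Proof{\noindent{\bf Proof}\quad}
\def\QED{\nolinebreak\hspace*{\fill}\ensuremath{\square}\par\medskip}
\def\ID{\mathrm{I}\Delta_0}
\def\BB{\mathrm{BB}}
\def\PHP{\mathrm{PHP}}
\def\PV{\mathrm{PV}}
\def\Diag{\mathrm{Diag}}
\def\D{\mathcal{D}}

\title{The strength of replacement over $\ID$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over $\ID$, replacement for sequences of length $\alpha(a)$ is equivalent to the existence of $a^{\alpha(a)}$. For $\alpha(a)=|a|$ this is the axiom $\Omega_1$, and it is an old problem whether $\ID+\Omega_1$ is $\Pi_1$-conservative over $\ID$. We solve the relativized problem, unconditionally: $\ID(R)+\Omega_1$ is not $\Pi_1$-conservative over $\ID(R)$. Replacement has new $\Pi_1$ consequences however slowly the length of the sequences grows, and these do not follow even from the full pigeonhole principle. The schemes for two lengths have different $\Pi_1$ consequences whenever one length outgrows every polynomial in the other.

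The separating sentence says that if all but one of the squares in a spherical diagram of permutations commute, then so does the last. It gives CNFs with tree-like resolution refutations of barely superpolynomial size, but with no polynomial size Frege refutations of any constant depth.

The proof rests on a switching lemma for random covers of a sphere.
\end{abstract}

\section{Introduction}

This paper asks whether the ability to collect a short sequence of witnesses into one number lets a weak theory prove new bounded statements. That ability is expressed by the replacement scheme $\BB(\alpha)$:
\begin{equation}\label{repl}
\forall i<\alpha(a)\,\exists x<a\;\phi(i,x)\;\rightarrow\;
\exists y\,\forall i<\alpha(a)\;\phi(i,[y]_i).
\end{equation}
Here $a\ge2$, $\phi$ is a bounded formula with parameters, $[y]_i$ is the $i$th digit of $y$ in base $a$, and $\alpha$ is a slowly growing function such as the binary length $|a|$, or $||a||$, or $\log^*a$.

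Cook and Thapen \cite{CT} studied versions of (\ref{repl}) over $V^0$, $\Delta^b_1$-CR and $\PV$. They showed that these theories do not prove replacement, and that over $V^0$ and $\PV$ the scheme for $\beta$ does not imply the scheme for $\alpha$ if $\alpha$ is superpolynomial in $\beta$. (Except for $V^0$, this assumes that factoring is hard.) In all three cases replacement is nevertheless conservative for universal sentences; see \cite{CT,zambella}. We show that the situation is different when the base theory has only polynomial growth.

The theory $\ID$ has the language $\{0,1,+,\cdot,\le\}$, basic algebraic axioms, and induction for bounded formulas. The relation $x^y=z$ has a bounded definition whose usual properties are provable \cite{HP}. The relativized theory $\ID(R)$ allows a new predicate $R$ in its formulas, and a $\Pi_1(R)$ sentence is the universal closure of a bounded formula in this language. By $\PHP$ we mean the scheme saying that no bounded formula gives each of $u+1$ pigeons one of $u$ holes without a collision.

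Over $\ID(R)$, the scheme $\BB(\alpha)$ is equivalent to the statement that $a^{\alpha(a)}$ always exists. If it exists then $y$ can be built by bounded induction, and for the converse take $\phi$ to be $x=1$. Hence $\BB(|x|)$ is the axiom $\Omega_1$, and $\ID+\BB(|x|)$ is essentially Buss's theory $S_2$. Wilkie and Paris \cite{WP} proved that total exponentiation is not $\Pi_1$-conservative over $\ID+\Omega_1$. Whether $\Omega_1$ is $\Pi_1$-conservative over $\ID$ has been one of the basic problems of the subject since then; see \cite{HP,krajicek} for background.

Our main result (theorem \ref{main}) is a negative answer for the relativized theories. If $\alpha$ outgrows every polynomial in $\beta$, then there is a $\Pi_1(R)$ sentence which is
\[
\mbox{provable in }\ID(R)+\BB(\alpha)
\quad\mbox{but not in}\quad
\ID(R)+\BB(\beta)+\PHP .
\]
In particular $\beta$ can be constant and $\alpha$ unbounded. It follows also that $V^0+\Omega_1$ is not $\forall\Sigma^B_0$-conservative over $V^0$. We do not settle the problem for $\ID$ without $R$.

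The result comes from a propositional lower bound. We define CNFs $\Diag(n,k)$, of size polynomial in $n$ and $k$, with tree-like resolution refutations of size $n^{O(k^2)}$. For every $d$ there is $\epsilon>0$ such that, for all large $k\le|n|$, their depth $d$ Frege refutations need size $n^{k^\epsilon}$, even with pigeonhole axioms (theorem \ref{lower}). As far as we know, these are the first formulas shown to have quasipolynomial size proofs in some constant depth and polynomial size proofs in none.

Earlier lower bounds miss this on one side or the other. The pigeonhole principle is hard for every constant depth \cite{ajtai}, but exponentially so \cite{KPW,PBI}. This separates growth rates above $\Omega_1$, but cannot separate $\Omega_1$ from $\ID(R)$. The formulas of Impagliazzo and Kraj\'\i\v{c}ek \cite{IK} need superpolynomial size at a given depth, but have polynomial size proofs at a larger one. The candidate usually considered has been the weak pigeonhole principle, which follows from $\Omega_1$ and from weaker growth axioms \cite{PWW,MPW,atserias}. Atserias, M\"uller and Oliva \cite{AMO} proved a superpolynomial lower bound for a variant of it, for refutations whose lines are DNFs. Our sentence is of a different kind, since it does not follow from $\PHP$.

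The proof uses several known ideas. We follow Ajtai's method \cite{ajtai}, with the evaluations of \cite{KPW,PBI} as presented in \cite{UF}. Lower bounds in the presence of pigeonhole axioms go back to \cite{ajtai2,BP}. The movable parity defect in section 3 is the one familiar from Tseitin's formulas \cite{tseitin}. Our restrictions, and the shape of our bound, are modelled on the circuit lower bound for small distance connectivity of Beame, Impagliazzo and Pitassi \cite{BIP}, which improved one of Ajtai \cite{ajtai3}. The counting in section 4 is in the spirit of Razborov's proof of the switching lemma \cite{razborov}.

Section 2 states the principle and derives it from replacement. Section 3 describes structures which locally look like counterexamples to it, and section 4 proves a switching lemma for them. Section 5 contains the lower bound, and section 6 its consequences for arithmetic.

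\section{Replacement and commuting diagrams}

Write $[n]$ for $\{0,\ldots,n-1\}$. The grid of side $k$ has vertices $(i,j)$ for $0\le i,j\le k$, with edges from $(i,j)$ to $(i+1,j)$ and to $(i,j+1)$. Take two copies of it, the {\em front} and the {\em back}, and identify their boundary vertices and edges. The result is a sphere made of $2k^2$ squares. Let $v_0$ be the vertex $(0,0)$ and let $Q_0$ be the back square at $v_0$. In any square we call the two directed paths between opposite corners $e_1e_2$ and $e_3e_4$.

Suppose that each edge carries a permutation of $[n]$. Our principle is that if every square other than $Q_0$ commutes, then the two paths around $Q_0$ agree on the argument $0$. Its negation is the CNF $\Diag(n,k)$. This has a variable $R_e(x,y)$ for each edge $e$ and all $x,y<n$, and the following clauses.
\begin{itemize}
\item[(D1)] Each $R_e$ is the graph of a permutation. That is, $\bigvee_yR_e(x,y)$ and $\bigvee_xR_e(x,y)$, together with $\neg R_e(x,y)\vee\neg R_e(x',y')$ whenever exactly one of $x=x'$ and $y=y'$ holds.
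\item[(D2)] For each square other than $Q_0$,
\[
\neg R_{e_1}(x,y)\vee\neg R_{e_2}(y,z)\vee\neg R_{e_3}(x,y')\vee R_{e_4}(y',z).
\]
\item[(D3)] For the square $Q_0$,
\[
\neg R_{e_1}(0,y)\vee\neg R_{e_2}(y,z)\vee\neg R_{e_3}(0,y')\vee\neg R_{e_4}(y',z).
\]
\end{itemize}
Using a polynomial tupling function, we also regard $\Diag(n,k)$ as a bounded formula about $R$ with free variables $n$ and $k$.

\begin{lemma}\label{upper}
$\ID(R)$ proves that if $n\ge2$, $k\ge1$ and $n^k$ exists, then $\neg\Diag(n,k)$. The CNF $\Diag(n,k)$ has a tree-like resolution refutation of size $n^{O(k^2)}$.
\end{lemma}

\Proof
Assume (D1) and (D2). A directed path has at most $2k$ edges, so the successive images of an element along it are coded by a number below $n^{2k+1}$. Hence the composition along a path has a bounded definition, and by induction on the length of the path it is a permutation.

In a rectangle whose squares all commute, the two boundary paths have the same composition. To see this, turn one path into the other by moving it across one square at a time, row by row, and use induction on the number of moves.

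Applying this to the whole front shows that the paths
\[
(0,0)\to(k,0)\to(k,k)\qquad\mbox{and}\qquad(0,0)\to(0,k)\to(k,k)
\]
have the same composition. Applying it to the back rectangles $[1,k]\times[0,k]$ and $[0,1]\times[1,k]$, we may replace them by
\begin{align*}
&(0,0)\to(1,0)\to(1,1)\to(1,k)\to(k,k),\\
&(0,0)\to(0,1)\to(1,1)\to(1,k)\to(k,k).
\end{align*}
These coincide from $(1,1)$ onwards, and that part is injective. So $Q_0$ commutes, contradicting (D3).

For the second claim, follow only the images of $0$ through this argument. Each move changes two edges, so we reach a false clause after looking up $O(k^2)$ values. Each lookup is an $n$-way branching on a clause of (D1).
\QED

\section{Covers and decision trees}

From now on $k$ is large and $n\ge2$. A {\em point} over a vertex $v$ is a pair $(v,x)$ with $x<n$. The point $(v_0,0)$ is the {\em anchor}. A {\em link} on an edge $e=(u,v)$ is a triple $(e,x,y)$, and it joins the points $(u,x)$ and $(v,y)$. We identify this link with the variable $R_e(x,y)$. We treat a set of links as an undirected graph, so that it has components and distances.

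Let $Q$ be a front square. A {\em $Q$-twist} is a map $\sigma$ from edges to $\{0,1\}$ whose sum is odd around $Q_0$ and $Q$, and even around every other square. To get one for the front square at $v_0$, put a single $1$ on an edge at $v_0$. Flipping $\sigma$ on the edge between $Q$ and a neighbouring front square $Q'$ turns a $Q$-twist into a $Q'$-twist, so twists exist for every $Q$.

A {\em naming} is a family $\pi=(\pi_v)$ of permutations of $[n]$, one for each vertex, with $\pi_{v_0}(0)=0$. We say that the point $(v,\pi_v(a))$ has {\em position} $a$. {\em Sheet $a$} consists of all links between points in position $a$.

A $Q$-twist $\sigma$ and a naming $\pi$ determine a {\em $Q$-cover}. This is the union of the sheets $2,\ldots,n-1$ with the {\em double sheet}
\[
\{\,(e,\pi_u(a),\pi_v(a\oplus\sigma(e)))\;:\;e=(u,v),\ a\in\{0,1\}\,\}.
\]
As a truth assignment, a $Q$-cover satisfies all of $\Diag(n,k)$ except for some clauses (D2) belonging to $Q$.

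We say that $Q$ is {\em remote} from a set of edges if none of them is a side of a square, front or back, in the same row or the same column as $Q$. We use the same word for links on those edges. An edge rules out at most two rows and two columns, so any set of fewer than $k/2$ edges has a remote square. For a set $p$ of fewer than $k/2$ links, choose $Q$ remote from $p$ and put
\[
\mu(p)=\Pr[\,p\subseteq M\,],
\]
where $M$ is the $Q$-cover given by a uniformly random $Q$-twist and naming.

\begin{lemma}
The number $\mu(p)$ does not depend on the choice of $Q$.
\end{lemma}

\Proof
Suppose $Q'$ is also remote from $p$. Travel through the front along the row of $Q$ and then along the column of $Q'$, and flip $\sigma$ on each edge crossed. This is a bijection from $Q$-twists to $Q'$-twists, and it changes no edge used by $p$.
\QED

A {\em condition} is a set $p$ of fewer than $k/2$ links with $\mu(p)>0$. So a condition lies in a $Q$-cover for every $Q$ remote from it, and its subsets are conditions. Two sets of links are {\em compatible} if their union is a condition.

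A {\em query} consists of a point $(v,x)$ and an edge at $v$. An {\em answer} is a link on that edge containing that point. A {\em tree} has height less than $k/2$ and asks a query at each internal node. We identify a node with the set $b$ of answers leading to it, and an internal node has one child for each answer $\ell$ such that $b\cup\{\ell\}$ is a condition. The leaves are called {\em branches}. Distinct branches are incompatible, since they answer some query differently.

\begin{lemma}\label{sum}
If $T$ is a tree of height $h$ and $|p|+h<k/2$, then
\[
\mu(p)=\sum_{b\ \mathrm{a\ branch\ of}\ T}\mu(p\cup b).
\]
In particular, if $p$ is a condition then it is compatible with a branch of $T$.
\end{lemma}

\Proof
At an internal node $b$, choose $Q$ remote from $p\cup b$ and from the edge queried. Each $Q$-cover contains exactly one answer, and answers omitted from the tree have probability $0$. So $\mu(p\cup b)$ is the sum of $\mu(p\cup b')$ over the children $b'$ of $b$.
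\QED

The next lemma says that a small set of links can reveal that it lies on the double sheet only if it is near the anchor.

\begin{lemma}\label{winding}
Let $K$ be a connected set of at most $w<k$ links in a $Q$-cover $M$, with $Q$ remote from $K$. If $K$ has two points over the same vertex, then some point of $K$ is within distance $2w+4$ of the anchor in $M$.
\end{lemma}

\Proof
The set $K$ must lie on the double sheet. A path in $K$ between the two points projects to a closed walk $W$, of length at most $w$, on which the twist $\sigma$ has odd sum. Let $B$ be the smallest rectangle containing the coordinates of the vertices of $W$. Its sides have length at most $w$. The walk crosses every row of squares of $B$, so by remoteness $Q$ is not in $B$.

Suppose that $v_0\notin B$. Then all squares in the front and back copies of $B$ are even. So on each copy there is a function $g$ from vertices to $\{0,1\}$ with $\sigma(u,v)=g(u)\oplus g(v)$. The intersection of the two copies is empty or connected, because $B$ does not meet two opposite sides of the grid. After adding a constant to one of the two functions, they therefore agree on the intersection. But then $\sigma$ has even sum on $W$, a contradiction.

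Hence $v_0\in B$, and any vertex of $W$ can be reached from $v_0$ in at most $2w$ steps. By first going around $Q_0$ if necessary, we can reach either point of the double sheet over that vertex from the anchor.
\QED

Let $2\le m\le n$. A {\em restriction} $\rho$ from $[n]$ to $[m]$ is given by a naming $\pi$, and a random restriction by a uniformly random naming. The sheets $m,\ldots,n-1$ are {\em fixed}, and points in positions below $m$ are {\em free}. For a set of links $p$, we say that $p^\rho$ is defined if every link of $p$ either lies on a fixed sheet or joins two free points. In that case
\[
p^\rho=\{\,(e,a,b)\;:\;e=(u,v),\ a,b<m,\ (e,\pi_u(a),\pi_v(b))\in p\,\}.
\]
Whenever we write $p^\rho$ we imply that it is defined.

If $M$ is a $Q$-cover over $[m]$, then renaming it by $\pi$ and adding the fixed sheets gives a $Q$-cover $\rho(M)$ over $[n]$. We have $p\subseteq\rho(M)$ exactly when $p^\rho\subseteq M$. Taking $Q$ remote from $p$, we see that
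\begin{equation}\label{lift}
\mbox{if $|p|<k/2$ and $p^\rho$ is a condition, then so is $p$.}
\end{equation}

A tree $T$ over $[n]$ restricts to a tree $T^\rho$ over $[m]$, which simulates $T$. A query at a point of a fixed sheet is answered from that sheet, and a query at a free point $(v,\pi_v(a))$ is asked at $(v,a)$. By (\ref{lift}), every answer that arises is available in $T$. The branches of $T^\rho$ are exactly those $b^\rho$ which are conditions, for $b$ a branch of $T$, and they inherit any labels. Restrictions compose, and $(T^\rho)^{\rho'}=T^{\rho\rho'}$.

\section{Hiding the double sheet}

Throughout this section $w$ is larger than a suitable absolute constant,
\begin{equation}\label{params}
4w^6<k\qquad\mbox{and}\qquad k^3\le m\le n^{1/(12w)},
\end{equation}
and $\D$ is a collection of sets of at most $w$ links over $[n]$. We think of $\D$ as a DNF. If many disjoint pieces among the free points could each make $\D$ true, then the far more numerous fixed sheets should already have done so. We begin by making this precise.

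Call a set of links {\em flat} if it avoids the anchor and each of its components has at most one point over each vertex. Given a restriction, let $F$ be the union of its fixed sheets. A {\em flower} consists of $p_1,\ldots,p_w\in\D$ and decompositions $p_j\setminus F=c_j\cup s_j$ into sets of links between free points such that, with $c=c_1\cup\ldots\cup c_w$,
\begin{itemize}
\item each $s_j$ is flat;
\item no two of the sets $c,s_1,\ldots,s_w$ have a point in common;
\item no member of $\D$ is contained in $F\cup c$.
\end{itemize}

\begin{lemma}\label{flower}
A random restriction from $[n]$ to $[m]$ has a flower with probability at most $n^{-w/2}$.
\end{lemma}

\Proof
Call the sheets $m-w^2,\ldots,m-1$ {\em spare}, and call a point {\em low} if its position is less than $m-w^2$. Let $A$ be the event that there is a set $c$ of at most $w^2$ links between low points such that
\begin{itemize}
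\item[(a)] no member of $\D$ is contained in $F\cup c$;
\item[(b)] whenever fewer than $w$ spare sheets are removed, the union of $F$, $c$ and the remaining spare sheets contains a member of $\D$.
\end{itemize}
We estimate $\Pr[A]$ in two ways.

First condition on the fixed sheets, which determine whether there is a flower. Suppose there is one. The sets $s_j$ have at most $w^2$ components altogether. Assign a different spare sheet to each component, and ask that all points of the component have that position. Ask also that the points of $c$ have specified low positions, distinct over each vertex and with position $0$ over $v_0$ reserved for the anchor. These demands are consistent, by flatness and disjointness and because $m>3w^2+1$. They concern at most $2w^2$ points. The positions of the free points are still uniformly random, so the demands are met with probability at least $m^{-2w^2}$.

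If they are met then $A$ holds. For (b), note that after fewer than $w$ removals some $s_j$ has lost none of its sheets. Therefore
\[
\Pr[A]\ge m^{-2w^2}\Pr[\mbox{there is a flower}].
\]

Now condition instead on the low points and on the {\em unordered} family $N$ of all fixed and spare sheets. The spare sheets are a uniformly random subset of $N$ of size $w^2$. The sphere has fewer than $m$ edges, so there are at most $m^{3w^2}$ choices for $c$. For each of them consider the following process, which depends only on $c$ and $N$. Take the first member of $\D$, in some fixed order, that is contained in the union of $c$ and the sheets remaining in $N$. Choose a remaining sheet containing one of its links, and remove that sheet. Do this $w$ times.

The process has at most $w^w$ complete runs. If $c$ satisfies (a) and (b), then some complete run removes only spare sheets. This is because (b) guarantees that a member of $\D$ is found at each step, and (a) guarantees that it uses a spare sheet. Any given $w$ distinct sheets are all spare with probability at most $(w^2/(n-m))^w$. Therefore
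\[
\Pr[A]\le m^{3w^2}\Big(\frac{w^3}{n-m}\Big)^w .
\]

Combining the two estimates and using (\ref{params}), the probability of a flower is at most
\[
\Big(\frac{w^3m^{5w}}{n-m}\Big)^w\le\Big(\frac{m^{6w}}{n}\Big)^w\le n^{-w/2}.
\]
\QED

\begin{lemma}\label{switch}
With probability at least $1-n^{-w/2}$ over a random restriction $\rho$ from $[n]$ to $[m]$, there is a tree over $[m]$, of height at most $w^6$, each branch of which either contains $p^\rho$ for some $p\in\D$ or is compatible with $p^\rho$ for no $p\in\D$.
\end{lemma}

\Proof
We build the tree for any $\rho$ which has no flower.

To {\em explore} a point $P$, keep asking unanswered queries at points whose distance from $P$, along the links obtained so far, is less than $4w$. Every node of the tree lies in a cover, and a component of a cover has at most two links on each edge. The edges involved have coordinates within $4w$ of those of $P$. So an exploration takes at most $8(8w+1)^2\le600w^2$ queries. By induction on distance, it has the following effect.
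\begin{itemize}
\item[$(*)$] If $P$ has been explored on the way to a node $b$, and $M\supseteq b$ is a cover, then $b$ contains every link of $M$ that has an end at distance less than $4w$ from $P$ in $M$.
\end{itemize}

The tree first explores the anchor and then proceeds in rounds. Let $b$ be the current node. If $b$ contains some $p^\rho$, or is compatible with none, we stop. Otherwise choose $p\in\D$ with $p^\rho$ compatible with $b$. Write $p^\rho=c\cup s$, where $c$ is the union of those components of $p^\rho$ which are contained in $b$, and $s$ is the union of the other components. The round consists of exploring every point of $s$.

The first exploration and $5w^2$ rounds take at most $(10w^3+1)600w^2\le w^6$ queries. So it is enough to show that we always stop after at most $5w^2$ rounds. Suppose instead that some node $b^*$ is reached after $5w^2$ rounds and contains no $p^\rho$. Let $p_j^\rho=c_j\cup s_j$ be the decomposition used in round $j$ on the way to $b^*$.

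Let $K$ be a component of $s_j$ and let $b$ be the node at the start of round $j$, so that $K\not\subseteq b$. Take a $Q$-cover containing $b\cup p_j^\rho$, with $Q$ remote from this set. Since $K$ has at most $w$ links, $(*)$ shows that $K$ contains no point explored earlier. It also shows that $K$ contains no point within distance $2w+4$ of the anchor, since $3w+4<4w$. So the sets $s_j$ have no points in common, and by lemma \ref{winding} they are flat.

Form a graph on the rounds by joining $i$ and $j$ whenever $c_i$ shares a point with $s_j$. There are no loops. Each $c_i$ has at most $2w$ points and so accounts for at most $2w$ edges. Hence the average degree is at most $4w$, and by Tur\'an's theorem there is an independent set of size at least $5w^2/(4w+1)\ge w$. Take $w$ rounds from it. The union of their sets $c_j$ is contained in $b^*$, so it contains no $p^\rho$. Returning to the original names of the free points, we have a flower. This is a contradiction.
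\QED

\section{Bounded depth Frege with pigeonhole axioms}

Fix a Frege system with connectives $\neg$ and $\vee$. The {\em disjuncts} of $\psi\vee\chi$ are those of $\psi$ together with those of $\chi$, and any other formula is its own only disjunct. Variables have depth $0$, negation does not change depth, and a disjunction is one deeper than its deepest disjunct. The size of a proof is its number of symbols.

We allow as additional axioms all formulas
\begin{equation}\label{php}
\bigvee_{i\le u}\neg\bigvee_{j<u}\theta_{ij}\ \vee\
\bigvee_{i<i'\le u}\ \bigvee_{j<u}\neg(\neg\theta_{ij}\vee\neg\theta_{i'j}),
\end{equation}
where $u\ge1$ and no $\theta_{ij}$ is a disjunction. This last requirement costs nothing, since we can prefix $\neg\neg$. For a refutation $\Pi$, let $\Gamma(\Pi)$ be the closure under subformulas of its lines and of the formulas $\bigvee_{i\le u}\theta_{ij}$ belonging to its axioms (\ref{php}). The number of formulas in $\Gamma(\Pi)$ is at most twice the size of $\Pi$.

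For a link $\ell=(e,x,y)$, let $S_\ell$ be the tree which asks for the image of $x$ along $e$, with the answer $\ell$ labelled $1$ and all other answers labelled $0$. Let $\Gamma$ be a set of formulas closed under subformulas, and let $\rho$ be a restriction from $[n]$ to $[m]$. An {\em evaluation} of $\Gamma$ over $\rho$, of height $h$, gives each $\phi\in\Gamma$ a tree $T_\phi$ over $[m]$ of height at most $h$, with branches labelled $0$ or $1$, such that
\begin{itemize}
\item[(E1)] $T_\ell=S_\ell^\rho$ for each variable $\ell$;
\item[(E2)] $T_{\neg\phi}$ is $T_\phi$ with the labels exchanged;
\item[(E3)] every $1$-branch of $T_\phi$ contains a $1$-branch of $T_\theta$ for some disjunct $\theta$ of $\phi$, and every $0$-branch of $T_\phi$ is incompatible with all such branches.
\end{itemize}
Note that (E3) is automatic if $\phi$ is not a disjunction. If $4h<k$, then restricting every tree by $\rho'$ gives an evaluation over $\rho\rho'$. Here incompatibility is preserved because of (\ref{lift}).

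\begin{lemma}\label{sound}
There is a constant $C$, depending only on the Frege system, such that if $\Pi$ is a refutation of $\Diag(n,k)$ and $Ch<k$, then $\Gamma(\Pi)$ has no evaluation of height $h\ge1$ over any restriction.
\end{lemma}

\Proof
Suppose there is one, over $\rho$. Every set of links below has size $O(h)$, and we choose $C$ so that all of them are smaller than $k/2$.

A condition {\em decides} $\phi$ if it contains a branch of $T_\phi$, and then the label of that branch is the value of $\phi$. By lemma \ref{sum} we can extend a condition to decide any further formula by adding at most $h$ links. Values respect negation by (E2). They also respect disjunction. Indeed by (E3), a condition deciding $\phi$ gives it value $1$ exactly when it contains a $1$-branch for one of the disjuncts of $\phi$, and we can apply this to $\psi$, $\chi$ and $\psi\vee\chi$.

Call $\phi$ {\em valid} if $T_\phi$ has no $0$-branch. We show that every line of $\Pi$ is valid. This is a contradiction, because the last line, which we may take to be $\neg(\ell\vee\neg\ell)$, gets value $0$ under any condition deciding its subformulas.

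{\em Rules.} Suppose the premises of an inference are valid and its conclusion has a $0$-branch. Extend this branch to decide the instances of all subformulas of the schematic rule, of which there are a constant number. The resulting values contradict the soundness of the rule.

{\em Clauses of $\Diag(n,k)$.} Suppose a clause has a $0$-branch $b$. Choose $Q$ remote from $b$ and from the edges mentioned in the clause, of which there are at most four. Take a $Q$-cover $M\supseteq b$. The $Q$-cover $\rho(M)$ satisfies the clause, and so satisfies one of its literals. By (E1) and (E2), $M$ contains a $1$-branch for that literal. This branch uses at most the edge of the literal, so it is compatible with $b$. This contradicts (E3).

{\em Pigeonhole axioms.} Suppose (\ref{php}) has a $0$-branch $b$. For a set of links $p$, let $a_{ij}(p)$ be the sum of $\mu(p\cup c)$ over the $1$-branches $c$ for $\theta_{ij}$. By lemma \ref{sum} we have $a_{ij}(p)\le\mu(p)$, and for any tree $T$ in the evaluation
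\begin{equation}\label{split}
a_{ij}(b)=\sum_{g\ \mathrm{a\ branch\ of}\ T}a_{ij}(b\cup g).
\end{equation}

Fix $i$ and let $T$ be the tree for $\bigvee_j\theta_{ij}$. By (E2) and (E3), any branch $g$ compatible with $b$ is a $1$-branch, and so contains a $1$-branch for some $\theta_{ij}$. For that $j$ we have $a_{ij}(b\cup g)=\mu(b\cup g)$. So (\ref{split}) gives $\sum_ja_{ij}(b)\ge\mu(b)$.

Now fix $j$ and let $T$ be the tree for $\bigvee_i\theta_{ij}$. If $g$ is a $0$-branch then $a_{ij}(b\cup g)=0$ for every $i$. If $g$ is a $1$-branch then it contains a $1$-branch for some $\theta_{ij}$, and we claim that $a_{i'j}(b\cup g)=0$ for all $i'\ne i$. Otherwise some condition extending $b$ gives both $\theta_{ij}$ and $\theta_{i'j}$ value $1$. A further extension then gives value $1$ to a disjunct of (\ref{php}), contradicting (E3). So (\ref{split}) gives $\sum_ia_{ij}(b)\le\mu(b)$.

Together these give $(u+1)\mu(b)\le u\mu(b)$, which is impossible since $\mu(b)>0$.
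\QED

\begin{theo}\label{lower}
There is a constant $W$ such that, whenever $w\ge W$ and
\[
w^{6^{d+1}}\le k\le|n|,
\]
every depth $d$ Frege refutation of $\Diag(n,k)$, with pigeonhole axioms allowed, has size greater than $n^{w/3}$.
\end{theo}

\Proof
Suppose $\Pi$ is such a refutation of size at most $n^{w/3}$. Put
\[
w_j=w^{6^j},\qquad n_0=n,\qquad n_{j+1}=\big\lfloor n_j^{1/(12w_j)}\big\rfloor .
\]
For $j\le d$ we have $w_j\le k^{1/6}$. Since $n\ge2^{k-1}$, this gives $n^{w/w_j}\ge k^3$ if $W$ is large. We also have $n_j\ge n^{w/w_j}$ for $j\le d$, by induction, since for $j<d$
\[
n_j^{1/(12w_j)}\ge n^{w/(12w_j^2)}\ge\big(n^{w/w_{j+1}}\big)^2\ge n^{w/w_{j+1}}+1 .
\]
Hence for each $j<d$, the inequalities (\ref{params}) hold with $w_j,n_j,n_{j+1}$ in place of $w,n,m$.

We show by induction on $j\le d$ that the formulas of depth at most $j$ in $\Gamma(\Pi)$ have an evaluation of height $w_j$, over some restriction from $[n]$ to $[n_j]$. For $j=0$ use the identity restriction and the trees $S_\ell$.

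Suppose we have the evaluation for $j<d$. For each disjunction $\phi\in\Gamma(\Pi)$ of depth $j+1$, let $\D_\phi$ be the collection of $1$-branches for its disjuncts. Take a random restriction $\rho$ from $[n_j]$ to $[n_{j+1}]$. The probability that the conclusion of lemma \ref{switch} fails for some $\D_\phi$ is at most
\[
2n^{w/3}\,n_j^{-w_j/2}\le2n^{w/3}\,n^{-w/2}<1 .
\]
So we may fix $\rho$ for which it never fails. Restrict all the existing trees by $\rho$. Let $T_\phi$ be the tree given by the lemma, with a branch labelled $1$ exactly when it contains $p^\rho$ for some $p\in\D_\phi$. Such a $p^\rho$ is a condition, and hence is a $1$-branch of the restricted tree for a disjunct of $\phi$. So (E3) holds. Extend to negations by (E2). All heights are now at most $w_j^6=w_{j+1}$.

At stage $d$ we have an evaluation of $\Gamma(\Pi)$ of height $w_d\le k^{1/6}$. For large $W$ this contradicts lemma \ref{sound}.
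\QED

Together with lemma \ref{upper} this gives the following.

\begin{cor}\label{prop}
Let $k(n)\le|n|$ be any unbounded function. The CNFs $\Diag(n,k(n))$ have tree-like resolution refutations of size $n^{O(k(n)^2)}$. They do not have polynomial size Frege refutations of any constant depth, even with pigeonhole axioms.
\end{cor}

\section{Replacement in $\ID(R)$ and $V^0$}

By a {\em length function} we mean a function $\alpha$ with a $\Delta_0$ graph which satisfies two requirements. First, $\ID$ proves that $\alpha$ is total and nondecreasing and that $1\le\alpha(x)\le|x|$ for $x\ge2$. Second, for some constant $c$ we have $\alpha(x^{|x|})\le(2\alpha(x))^c$ for all natural numbers $x\ge2$. Examples are $|x|$, $||x||$, $\log^*x$ and the constant $1$.

We say that $\alpha$ {\em outgrows every polynomial in} $\beta$ if for each $c$ there are infinitely many $n$ with $\alpha(n)>(2\beta(n))^c$. Some such hypothesis is needed for a separation. If $\ID$ proves $\alpha\le(2\beta)^c$, then $\BB(\beta)$ implies $\BB(\alpha)$, by iterating the map $x\mapsto x^{2\beta(x)}$ a total of $c$ times.

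We use the translation of Paris and Wilkie \cite{PW} (see also \cite{krajicek}). It says that if $\psi$ is bounded and $\ID(R)\vdash\forall\bar x\,\psi(\bar x)$, then the propositional translations of the sentences $\psi(\bar n)$ have constant depth Frege proofs of size polynomial in $\bar n$. The same holds for $\ID(R)+\PHP$ if pigeonhole axioms are allowed. To see this, treat the finitely many instances of $\PHP$ used as hypotheses, and bound their parameters by a polynomial in $\bar x$ using Parikh's theorem.

\begin{theo}\label{main}
Let $\alpha$ and $\beta$ be length functions such that $\alpha$ outgrows every polynomial in $\beta$. Then the $\Pi_1(R)$ sentence
\[
\forall n\ge2\ \ \neg\Diag(n,\alpha(n))
\]
is provable in $\ID(R)+\BB(\alpha)$ but not in $\ID(R)+\BB(\beta)+\PHP$.
\end{theo}

\Proof
The first claim is lemma \ref{upper}. Suppose that the second theory also proves the sentence. Let $f(x)=x^{2\beta(x)}$, and let $f^j$ be its $j$th iterate. We claim that for some $j\in\mathbb{N}$,
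\begin{equation}\label{bounded}
\ID(R)+\PHP\ \vdash\ n\ge2\wedge N=f^j(n)\rightarrow\neg\Diag(n,\alpha(n)).
\end{equation}

If not, then by compactness there is a model of $\ID(R)+\PHP$ with an element $n\ge2$ such that $\Diag(n,\alpha(n))$ holds and $f^j(n)$ exists for every standard $j$. The elements lying below some $f^j(n)$ form an initial segment closed under $+$, $\cdot$ and $f$. Bounded formulas are absolute to this segment, so it satisfies $\ID(R)$, $\PHP$ and $\Diag(n,\alpha(n))$. Being closed under $f$, it satisfies $\BB(\beta)$. This contradicts our supposition and proves the claim.

By the second requirement on length functions, $f^j(n)\le n^{(2\beta(n))^{O(1)}}$. Translate (\ref{bounded}) at the true value $N=f^j(n)$. We obtain constants $c$ and $d$ such that, for every $n\ge2$, the CNF $\Diag(n,\alpha(n))$ has a depth $d$ refutation with pigeonhole axioms of size at most $n^{(2\beta(n))^c}$.

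Let $w$ be the larger of $W$ and $3(2\beta(n))^c$. Since $\alpha$ outgrows every polynomial in $\beta$, there is $n\ge2$ with $w^{6^{d+1}}\le\alpha(n)\le|n|$. For this $n$, theorem \ref{lower} says that no such refutation exists.
\QED

The scheme $\BB(1)$ is already provable in $\ID(R)$, so taking $\beta=1$ answers the relativized conservativity problem.

\begin{cor}
$\ID(R)+\Omega_1$ is not $\Pi_1(R)$-conservative over $\ID(R)$. Neither is $\ID(R)+\BB(\alpha)$, for any unbounded length function $\alpha$. Moreover, over $\ID(R)$ the schemes
\[
\BB(|x|),\quad\BB(||x||),\quad\BB(|||x|||),\quad\ldots
\]
have strictly decreasing sets of $\Pi_1(R)$ consequences.
\end{cor}

Finally we return to the two-sorted theory $V^0$, where a string variable can play the part of $R$. The scheme $\BB(\Sigma^B_0)$ of \cite{CT} collects strings into a string, whereas $\BB(\alpha)$, taken for $\Sigma^B_0$ formulas, collects numbers into a number. The first does not yield even the $\forall\Sigma^B_0$ consequences of the second.

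\begin{cor}
For every unbounded length function $\alpha$, there is a $\forall\Sigma^B_0$ sentence which is provable in $V^0+\BB(\alpha)$, and hence in $V^0+\Omega_1$, but not in $V^0+\BB(\Sigma^B_0)$.
\end{cor}

\Proof
Take the sentence of theorem \ref{main}, with $R$ replaced by a universally quantified string. The proof of lemma \ref{upper} uses only $\Sigma^B_0$ induction and so goes through in $V^0$. On the other hand, $V^0+\BB(\Sigma^B_0)$ is $\forall\Sigma^B_0$-conservative over $V^0$ \cite{zambella}, and the $\Sigma^B_0$ theorems of $V^0$ translate into polynomial size, constant depth Frege proofs \cite{CN}. By corollary \ref{prop} our sentence has no such proofs.
\QED

\end{document}
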